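\documentclass{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bV}{\overline V}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Noise-induced chaos in the quadratic family]{Expansion at the noise scale and noise-induced chaos in the quadratic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a real quadratic map with uniform additive noise has positive Lyapunov exponent as soon as it expands at a single scale, determined by the noise. We deduce that every finitely renormalizable quadratic map whose cycles are all repelling has positive exponent for all small noise amplitudes, with no condition on its critical orbit. We also locate the transition to chaos in every sufficiently isolated periodic window.
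\end{abstract}

\maketitle

\section{Introduction and motivation}

The Lyapunov exponent of a quadratic map depends on the parameter in a very irregular way. It is negative on an open and dense set, it is positive on a set of positive measure, and it vanishes for some maps which are topologically mixing. Numerical experiments going back to \cite{CFH} show that a small amount of noise erases much of this structure: narrow periodic windows disappear and the exponent becomes positive.

This noise-induced chaos has been studied numerically, for the period three window of the logistic map, in \cite{SDLR,BL}. Tenaglia \cite{T} proves it for a toy model, an expanding circle map into which a sink has been inserted, by comparing the stationary density with a quasi-stationary one. The logistic map, which motivates the model, is left open there. In this paper we treat the logistic family itself.

We use the normal form $f(x)=x^2+c$. The change of variable $x=a(\frac12-y)$ conjugates $y\mapsto ay(1-y)$ to $f$, with $c=a/2-a^2/4$. We consider the Markov chain
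\begin{equation}\label{chain}
x_{n+1}=f(x_n)+\omega_n ,
\end{equation}
where the $\omega_n$ are independent and uniform on $[-\sigma,\sigma]$, and we write $\lambda(c,\sigma)$ for its Lyapunov exponent. Our results can be summarized as follows.
\begin{itemize}
\item The noise and the critical orbit determine a length $r_\sigma$. If no forward image of $[-r_\sigma,r_\sigma]$ fits into a fixed multiple of this interval, and some forward image covers the critical point, then $\lambda(c,\sigma)>0$ (Theorem~\ref{thm1}). The multiple is an absolute constant, and the condition involves finitely many iterates.
\item If $c>-2$, all cycles of $f$ are repelling, and $f$ is at most finitely renormalizable, then $\lambda(c,\sigma)>0$ for \emph{all} small $\sigma$ (Theorem~\ref{thm2}).
\item In every sufficiently isolated periodic window the exponent is positive on an explicit range of amplitudes, and at the centre of the window it is negative below an explicit amplitude (Theorem~\ref{thm3}).
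\end{itemize}

The second statement assumes nothing about the growth or the recurrence of the critical orbit. It applies to Johnson's maps without an absolutely continuous invariant probability \cite{J}, and to the non-renormalizable maps of Hofbauer and Keller \cite{HK}, which have no physical measure or a physical measure on a repelling fixed point. For these maps the deterministic exponent is zero almost everywhere \cite{K,A}. The noise therefore creates the positive exponent, however small it is.

Two difficulties have to be overcome. First, the derivatives along the critical orbit may be very small for a very long time. The largest possible effect of the noise is then much greater than its typical effect, and one cannot bind all random orbits to the critical orbit. We work instead with a negative moment of the derivative, in the spirit of moment Lyapunov exponents \cite{Ar}. If $\lambda\le0$, a certain linear inequality has a non-zero solution, and we prove a Liouville theorem for this inequality in which only variances appear. Second, there may be infinitely many scales at which $f$ does not expand. By the decay of geometry \cite{L94,GSS,S06}, at such a scale the return map is almost a quadratic polynomial. We treat these scales by renormalizing the chain. The delicate case is an almost parabolic return map, for which we construct a barrier.

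Earlier results on small random perturbations of chaotic unimodal maps assume that the critical orbit is expanding. Katok and Kifer \cite{KK} treat Misiurewicz maps, and Benedicks and Young \cite{BeY} and Baladi and Viana \cite{BV} treat maps of Benedicks--Carleson type. The weakest assumption we know of is that of Shen \cite{S13}, who proves expansion of random orbits and strong stochastic stability when $\sum_n|Df^n(c)|^{-1}<\infty$. The idea of studying returns to a critical neighbourhood whose size is set by the noise comes from these works. Our hypothesis is a single-scale form of the backward contraction property of \cite{R,BRSS}, on which \cite{S13} also relies.

The destruction of sinks by noise was proved by Lian and Stenlund \cite{LS} and by Blumenthal and Yang \cite{BlY} for circle maps which are strongly expanding outside a small critical region. The finite-time criterion of \cite{BlY} is the closest analogue of Theorem~\ref{thm1}. It requires a large parameter, and critical orbits which stay away from the critical set during the relevant time. Neither is needed here.

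Our constants are not computed. In particular, we do not settle the single parameter $a=3.83$ of \cite{BL,T}. Nor do we treat the small-noise limit at infinitely renormalizable parameters such as the Feigenbaum point.

\section{Statement of the results}
\subsection{Hypotheses and main result}

We write $B(x,w)=[x-w,x+w]$ and $B_r=B(0,r)$, and $\D(x,w)$ for the open complex disc. The following hypothesis is in force throughout. It guarantees that the chain \eqref{chain} preserves $I_c:=B_{\sqrt{2|c|}}$.

\begin{hypothesis}\label{H1}
We have $-2<c<0$ and $0<\sigma\le\sqrt{2|c|}-|c|$.
\end{hypothesis}

\begin{proposition}\label{unique}
The chain has a unique stationary probability measure $\mu$ on $I_c$, and $\mu$ has a bounded density.
\end{proposition}

\begin{proof}
Existence follows from compactness, and the density is at most $1/(2\sigma)$. The support $A$ of a stationary measure satisfies $A=f(A)+[-\sigma,\sigma]$, so it is a finite union of intervals and $f(A)\subset\operatorname{int}A$. If $0\notin A$, some iterate of $f$ maps a component of $A$ monotonically into its interior. Then $\operatorname{int}A$ contains a non-repelling cycle, which attracts the critical orbit by Fatou's theorem. In both cases the critical orbit eventually lies in $A$, so any two supports intersect. The chain is strong Feller, so distinct ergodic stationary measures have disjoint supports.
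\end{proof}

The Lyapunov exponent is
\[
\lambda(c,\sigma):=\int\log|f'|\,d\mu=\lim_{n\to\infty}\frac1n\sum_{k<n}\log|f'(x_k)|,
\]
where the limit holds almost surely for the stationary chain. Put
\[
c_j:=f^j(0),\qquad D_j:=|Df^{j-1}(c)|,\qquad p(r):=\inf\{j\ge1:|c_j|<r\}\in\mathbb N\cup\{\infty\}.
\]
To first order, a kick of size $\sigma$ at the point $c_j$ has the same effect as a kick of size $\sigma/D_j$ at the critical value. The noise collected by the critical orbit before it returns to $(-r,r)$ is therefore measured by
\begin{equation}\label{eta}
\eta(r):=\sigma\Big(\sum_{j=1}^{p(r)}D_j^{-2}\Big)^{1/2}.
\end{equation}
This function is non-increasing and left-continuous, and it equals $\sigma$ for $r>|c|$. We compare it with $r^2$, the length of $f(B_r)$.

\begin{definition}\label{defexp}
The \emph{noise scale} is $r_\sigma:=\max\{r>0:\eta(r)\ge r^2\}$. For $K>1$, a scale $r\in(0,2/K]$ is \emph{$K$-expanding} if
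\begin{itemize}
\item $f^j(B_r)\not\subset B_{Kr}$ for every $j\ge1$;
\item $0\in\operatorname{int}f^n(B_r)$ for some $n\ge1$.
\end{itemize}
\end{definition}

It is enough to check the first condition for $j\le n$, because it then gives $f^{n+j}(B_r)\supset f^j(B_r)$ for all $j\ge1$. If $r$ is $K$-expanding and $1\le L<K$, then $Lr$ is $(K/L)$-expanding. We can now state the main criterion.

\begin{theorem}\label{thm1}
There is an absolute constant $K_0$ such that, if Hypothesis~\ref{H1} holds and the noise scale $r_\sigma$ is $K_0$-expanding, then $\lambda(c,\sigma)>0$.
\end{theorem}

\section{Applications: transition to chaos}

\begin{definition}
An interval $J=B_b$ is \emph{restrictive of period} $p\ge2$ if $J,f(J),\dots,f^{p-1}(J)$ have disjoint interiors, $f^p(J)\subset J$, and one endpoint of $J$ is a fixed point of $f^p$ with multiplier at least $1$. The map $f$ is \emph{at most finitely renormalizable} if the periods of its restrictive intervals are bounded.
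\end{definition}

\begin{theorem}\label{thm2}
Let $c\in(-2,0)$. Suppose that $f$ is at most finitely renormalizable and that all its cycles are repelling. Then there is $\sigma_0>0$ such that
\[
\lambda(c,\sigma)>0\qquad\text{for all }0<\sigma<\sigma_0 .
\]
\end{theorem}

If $f$ has an attracting cycle, then clearly $\lambda(c,\sigma)<0$ for small $\sigma$. The sign of the exponent for small noise is thus determined at every $c\in(-2,0)$ which is neither parabolic nor infinitely renormalizable. It is negative if there is a sink, and positive otherwise.

The next theorem says how much noise destroys a window. For a restrictive interval $B_b$ of period $p$, put
\[
R:=\min_{1\le j<p}|c_j|,\qquad \Gamma_1:=\sum_{j=1}^pD_j^{-1},\qquad \Gamma_2:=\Big(\sum_{j=1}^pD_j^{-2}\Big)^{1/2}.
\]

\begin{theorem}\label{thm3}
There is an absolute constant $K$ with the following property. Suppose that Hypothesis~\ref{H1} holds and that $f$ has a restrictive interval $B_b$ of period $p$ with $R\ge Kb$. Then
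\begin{itemize}
\item if $Kb^2/\Gamma_2\le\sigma\le R^2/(K\Gamma_2)$, then $\lambda(c,\sigma)>0$;
\item if $c_p=0$ and $\sigma\le b^2/(K\Gamma_1)$, then $\lambda(c,\sigma)<0$.
\end{itemize}
If $R/b$ exceeds an absolute constant, the amplitude $Kb^2/\Gamma_2$ satisfies Hypothesis~\ref{H1}.
\end{theorem}

The first item holds whatever the dynamics inside the window. We always have $1\le\Gamma_2\le\Gamma_1\le\sqrt p\,\Gamma_2$. Along any family of centres on which $\Gamma_1$ is bounded and $R/b$ is large, the transition therefore takes place at $\sigma\asymp b^2$. The ratio $R/b$ is large whenever the renormalization has a quadratic-like extension of large modulus; see \cite{L97} for combinatorial conditions which ensure this.

\section{Preliminaries on negative moments}

The letter $C$ denotes an absolute constant, except in Section~\ref{sec6}. We use the Koebe distortion and one-quarter theorems, and the following classical facts \cite{MS}.
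\begin{itemize}
\item If $f^m$ maps an open interval $L$ diffeomorphically onto $L'$, its inverse extends univalently to every disc with a diameter in $L'$. Since the Schwarzian derivative is negative, $|Df^m|^{-1/2}$ is convex on $L$, and $f^m\colon L\to L'$ does not decrease hyperbolic lengths.
\item Every non-repelling cycle attracts the critical orbit. If there is no such cycle, every subinterval of $[c,-c]$ has an image which contains $0$ in its interior.
\end{itemize}

\subsection{Subsolutions}
Let $0<t\le\frac12$ and $s:=1+t$. For a function $V$ on $\R$ we write
\[
\bV(y):=\frac1{2\sigma}\int_{B(y,\sigma)}V,\qquad \av{x,w}:=w^{-s}\int_{B(x,w)}V .
\]
A \emph{subsolution} is an even function $V\ge0$ such that $|x|^tV(x)$ is bounded and continuous, and
\begin{equation}\label{sub}
V(x)\le|f'(x)|^{-t}\,\bV(f(x))\qquad\text{for all }x\ne0 .
\end{equation}

\begin{proposition}\label{KR}
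If $\lambda(c,\sigma)\le0$, then for every $t\in(0,\frac12]$ there is a non-zero subsolution.
\end{proposition}

\begin{proof}
Let $\mathcal Tg(x):=\frac1{2\sigma}\int_{B(f(x),\sigma)}|2y|^{-t}g(y)\,dy$. This is a positive operator on bounded continuous functions. It is compact, because the image of the unit ball is equicontinuous and tends to zero uniformly at infinity. Jensen's inequality gives
\[
\int\mathcal T^n1\,d\mu=\E\prod_{k=1}^n|f'(x_k)|^{-t}\ge e^{-nt\lambda}\ge1,
\]
so the spectral radius is at least $1$. By the Krein--Rutman theorem it is an eigenvalue, with an eigenfunction $g\ge0$. Then $g$ is even and $g\le\mathcal Tg$, and we take $V(x)=|2x|^{-t}g(x)$.
\end{proof}

\subsection{Estimates along an orbit}
A \emph{tower} is a finite sequence of real-symmetric univalent maps $\varphi_k$ on $\D(0,1000)$ with $\varphi_{k+1}=f\circ\varphi_k$. Given a subsolution, we put
\[
w_k:=|\varphi_k'(0)|,\quad \sigma_k:=\sigma/w_k,\quad V_k:=|\varphi_k'|^{-t}\,V\circ\varphi_k,\quad \bV_k:=|\varphi_k'|^{-t}\,\bV\circ\varphi_k .
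\]
In the coordinate $\varphi_k$, translations become the flow of the vector field $a_k:=\varphi_k'(0)/\varphi_k'$. On $[-10,10]$ this field lies between $0.9$ and $1.1$, and its derivatives are bounded by absolute constants. Let $\xi$ be uniform on $[-1,1]$, and let $\Phi_{k,\xi}$ be the flow at time $\sigma_k\xi$. By \eqref{sub} and the definitions,
\begin{equation}\label{step}
V_{k-1}\le\bV_k,\qquad \bV_k=\E\big[(\Phi_{k,\xi}')^{-t}\,V_k\circ\Phi_{k,\xi}\big],
\end{equation}
the second relation wherever the flow is defined. For a smooth test function $\chi$, a change of variable gives
\begin{equation}\label{dual}
\int\chi\bV_k=\int(N_k\chi)V_k,\qquad N_k\chi:=\E\big[(\Phi_{k,\xi}')^s\,\chi\circ\Phi_{k,\xi}\big]=\E\,e^{\sigma_k\xi\mathcal D_k}\chi,
\end{equation}
where $\mathcal D_k\chi:=a_k\chi'+sa_k'\chi$. Since $\xi$ is centred, the Taylor expansion of $N_k\chi$ begins with $\chi+\frac16\sigma_k^2\mathcal D_k^2\chi$.

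\begin{lemma}\label{transport}
Let $\varphi_0,\dots,\varphi_n$ be a tower with $\sigma_k\le1$ for $k\ge1$. Then
\[
\int_{-5}^5V_0\le\int_{-8}^8V_n+C\sum_{k=1}^n\sigma_k^2\int_{-8}^8V_k .
\]
\end{lemma}

\begin{proof}
Take a smooth $0\le\chi\le1$, equal to $1$ on $[-5,5]$ and supported in $[-6,6]$. Then $N_k\chi\le\chi+C\sigma_k^2\mathbf 1_{[-8,8]}$. Apply \eqref{step} and \eqref{dual} $n$ times.
\end{proof}

The next lemma turns averages into pointwise bounds once a definite amount of noise has been collected, possibly in many tiny steps. Its proof combines a Malliavin-type integration by parts with the weighted supremum familiar from interior estimates for parabolic equations.

\begin{lemma}\label{smooth}
Let $\varphi_1,\dots,\varphi_n$ be a tower with $\sum_k\sigma_k^2\ge v_0^2$, where $0<v_0\le1$. Then
\begin{equation}\label{smax}
\sup_{[-1,1]}\bV_1\le\frac C{v_0}\max_k\,w_k^{-s}\int_{B(\varphi_k(0),3w_k+\sigma)}V .
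\end{equation}
If moreover $\sigma_k\le1$ for all $k$, then
\begin{equation}\label{smean}
\sup_{[-1,1]}\bV_1\le\frac C{v_0^3}\sum_k\sigma_k^2\int_{-8}^8V_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the maximum in \eqref{smax}. The definitions give
\begin{equation}\label{trivial}
\sup_{[-2,2]}\bV_k\le CA/\sigma_k,\qquad \int_{-2}^2\bV_k\le CA .
\end{equation}
For $|u|<2$ put $d(k,u):=\min\{2-|u|,(\sigma_k^2+\dots+\sigma_n^2)^{1/2}\}$, and let $M:=\sup_{k,u}d(k,u)\bV_k(u)<\infty$. To prove \eqref{smax} it is enough to show that $M\le CA$.

Fix $(k,u)$, write $d=d(k,u)$, and let $\eps$ be a small absolute constant. Let $l\ge k$ be the first index with $\sigma_k^2+\dots+\sigma_l^2>2\eps^2d^2$, and put $v^2:=\sum_{k\le i<l}\sigma_i^2\le2\eps^2d^2$. Then $\sigma_l\ge\eps d$ or $v\ge\eps d$.

Take independent copies $\xi_i$ of $\xi$. Put $u_{k-1}=u$, and for $k\le i<l$ let $u_i$ be the point of $[-2,2]$ closest to $\Phi_{i,\xi_i}(u_{i-1})$. Let $J_i:=\prod_{k\le j\le i}\Phi_{j,\xi_j}'(u_{j-1})$. Let $\mathcal B$ be the event that $|u_i-u|>\sqrt\eps\,d$ or $|\log J_i|>\sqrt\eps$ for some $i<l$. Let $\tau$ be the first such $i$, with $\tau=l-1$ outside $\mathcal B$. Up to time $\tau$ the points $u_i$ lie in $(-2,2)$, and the increments of $u_i$ and $\log J_i$ have size $O(\sigma_i)$ and conditional mean $O(\sigma_i^2)$. Doob's inequality gives $\mathbb P(\mathcal B)\le C\eps$. Moreover $d(\tau+1,u_\tau)\ge(1-C\sqrt\eps)d$. By \eqref{step} and optional stopping,
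\begin{equation}\label{stop}
\bV_k(u)\le\E\big[J_\tau^{-t}\bV_{\tau+1}(u_\tau)\big],\qquad J_\tau^{-t}\bV_{\tau+1}(u_\tau)\le(1+C\sqrt\eps)M/d .
\end{equation}

If $\sigma_l\ge\eps d$, then \eqref{trivial} and \eqref{stop} give $d\bV_k(u)\le C\eps M+CA/\eps$.

Suppose that $v\ge\eps d$. The function $F:=u_{l-1}$ is Lipschitz and non-decreasing in each $\xi_i$, and $\partial_iF\ge\sigma_i/2$ outside $\mathcal B$. Let $P(y):=\int_{-2}^y\bV_l$, so that $0\le P\le CA$. Integration by parts gives
\[
\E\Big[\bV_l(F)\sum_i\sigma_i(1-\xi_i^2)\,\partial_iF\Big]=\E\Big[P(F)\sum_i2\sigma_i\xi_i\Big]\le CAv .
\]
The variable $Z:=\sum_i\sigma_i^2(1-\xi_i^2)$ lies in $[0,v^2]$ and has mean $2v^2/3$. Hence the event $\mathcal E:=\{Z\ge v^2/3\}\setminus\mathcal B$ has probability at least $\frac12-C\eps$, and $\E[\bV_l(F)\mathbf 1_{\mathcal E}]\le CA/v$. By \eqref{stop},
\[
d\bV_k(u)\le(1+C\sqrt\eps)(\tfrac12+C\eps)M+CA/\eps .
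\]
For small $\eps$ the two cases together give $M\le\frac34M+CA$. This proves \eqref{smax}.

For \eqref{smean}, choose $m$ so that both $\sum_{k\le m}\sigma_k^2$ and $\sum_{k\ge m}\sigma_k^2$ are at least $v_0^2/2$. Applied to $\varphi_1,\dots,\varphi_m$, the bound \eqref{smax} is at most $Cv_0^{-1}\max_{k\le m}\int_{-5}^5V_k$. Now apply Lemma~\ref{transport} from $k$ to each $l\ge m$, and average over $l$ with the weights $\sigma_l^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

In Sections \ref{s51}--\ref{s53}, $r$ is a $K$-expanding scale, where $K$ exceeds a large absolute constant. Orbits are now deterministic, and we write $x_k=f^k(x)$.

\subsection{A scale function}\label{s51}
Let $W_j:=f^j(B_r)$, and put
\[
\rho(x):=\min_{j\ge0}\max_{y\in W_j}|x-y|,\qquad \rho_1(x):=\min_{j\ge1}\max_{y\in W_j}|x-y| .
\]
Every $W_j$ contains one of $W_0,\dots,W_n$, with $n$ as in Definition~\ref{defexp}, so the minima exist and are bounded below. Both functions are $1$-Lipschitz, and
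\[
\rho(x)=\min\{|x|+r,\rho_1(x)\},\qquad \rho_1(0)\ge Kr,\qquad \rho_1(c)\le r^2 .
\]
We call $x$ \emph{$m$-free} if $|x_k|\ge r$ for $0\le k<m$, and we put $e_m(x):=|Df^m(x)|\rho(x)/\rho(x_m)$.

\begin{lemma}\label{koebe}
Let $x$ be $m$-free, with $m\ge1$. The branch of $f^{-m}$ sending $x_m$ to $x$ is univalent on $\D(x_m,\rho_1(x_m))$, and $|Df^m(x)|\rho(x)\ge\rho_1(x_m)/4$.
\end{lemma}

\begin{proof}
Let $y$ be a finite endpoint of the maximal interval around $x$ on which $f^m$ is monotone. Then $f^l(y)=0$ for some $l<m$. So $f^l([x,y])$ contains one half of $B_r$, and $f^m([x,y])\supset W_{m-l}$. This proves the first claim. The image of the disc contains $\D(x,\rho_1(x_m)/(4|Df^m(x)|))$. It contains no $W_j$, since otherwise $W_{j+m}$ would lie in the open disc $\D(x_m,\rho_1(x_m))$.
\end{proof}

In particular, for such $x$ and $m$,
\begin{equation}\label{exp}
e_m(x)\ge\tfrac14,\qquad\text{and}\qquad e_m(x)\ge\tfrac1{16}(K-3)\quad\text{if }|x_m|\le3r .
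\end{equation}
For the critical orbit we obtain
\begin{equation}\label{crit}
D_jr^2\ge\rho_1(c_j)/4\qquad(1\le j\le p(r)).
\end{equation}

Put $\kappa:=1/8000$. Let $x$ be $m$-free, let $w_k:=|Df^k(x)|w$, and suppose that $w_k<\kappa\rho(x_k)$ for $0\le k<m$. The map $f$ is univalent on $\D(x_{m-1},\rho(x_{m-1})/2)$, and by Lemma~\ref{koebe} the pull-back of this disc contains $\D(x,1000w)$. So the maps $u\mapsto f^k(x+wu)$, $0\le k\le m$, form a tower. If also $\sigma\le w_k$ for $1\le k\le m$, Lemma~\ref{transport} gives
\begin{equation}\label{move}
\av{x,w}\le C\av{x_m,10w_m}+C\sum_{k=1}^m\frac{\sigma^2}{w_k^2}\av{x_k,10w_k}.
\end{equation}

\begin{lemma}\label{labels}
We have $\sigma^2\int_\R\rho^{-3}\le C\eta(r)^2/r^4$.
\end{lemma}

\begin{proof}
Given $x$, take $W_j\subset B(x,\rho(x))$. If $\rho(y)<|W_j|/4$ for some $y\in W_j$, replace $W_j$ by an interval $W_{j'}\subset B(y,\rho(y))$, which is less than half as long. After finitely many steps we have $W_j\subset B(x,2\rho(x))$ and $\rho\ge|W_j|/4$ on $W_j$. In particular $\int_{W_j}\rho^{-1}\le4$. If $j=0$, then $|x|+r\le2\rho(x)$.

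Let $j\ge1$. Suppose that $W_k$ meets $(-r,r)$ for some $1\le k\le j$, and take the last such $k$. Then $W_k$ contains $[r,Kr]$ or $[-Kr,-r]$, and all points of that interval are $(j-k)$-free. By \eqref{exp}, $\int_{W_j}\rho^{-1}\ge\frac14\log(K/2)$, which is impossible for large $K$. Hence $j<p(r)$ and all points of $W_1$ are $(j-1)$-free. By Lemma~\ref{koebe}, $f^{j-1}\colon W_1\to W_j$ has bounded distortion. Therefore $|x-c_j|+D_jr^2\le C\rho(x)$.

We have shown that
\[
\rho(x)^{-3}\le C(|x|+r)^{-3}+C\sum_{1\le j<p(r)}(|x-c_j|+D_jr^2)^{-3}.
\]
Integrate, and use $r\le2$ and $D_1=1$.
\end{proof}

\subsection{The noise collected by a free orbit}
Our next aim is to show that no free orbit collects much more noise than the critical one. For this we have to exclude almost neutral returns. We start with a uniform bound on multipliers. The use of the two closest points of the cycle goes back to Martens, de Melo and van Strien \cite{MMS}.

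\begin{lemma}\label{mult}
There is an absolute constant $\kappa_0>0$ such that, if $f^k(q)=q$, $Df^k(q)>0$, and the orbit $O$ of $q$ avoids $(-r,r)$, then $Df^k(q)\ge1+\kappa_0$.
\end{lemma}

\begin{proof}
We may assume that $k$ is the period or twice the period, and that $q$ realizes the least distance $d$ between two points of $O$. For a fixed point put $d=\infty$. Let $F=f^k$ and $\nu=DF(q)$, and let $L$ be the maximal open interval around $q$ on which $F$ is monotone.

If $y$ is a finite endpoint of $L$, then $F([q,y])\not\subset[q,y]$. Otherwise all iterates of $f$ would be monotone on $[q,y]$, one of whose images contains half of $B_r$. This contradicts Definition~\ref{defexp}. Also $F(x)>x$ for large $x$. Since $\{DF>1\}\cap L$ is an interval, it follows that $\nu>1$ and $|F(x)-q|>|x-q|$ on $L\setminus\{q\}$. In particular $L\cap O=\{q\}$.

Let $\varrho:=\min\{2d,\operatorname{dist}(q,\partial F(L))\}$, and rescale so that $q=0$ and $\varrho=1$. Let $H$ be the inverse of $F|_L$. The function $(H')^{-1/2}$ is concave, so $H'(x)\ge\nu^{-1}(1-ax)^{-2}$ on $(-1,1)$ for some $|a|\le1$. Hence
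\[
\frac{|x|}{\nu(1-ax)}\le|H(x)|\le|x|,\qquad\text{and so}\qquad|a|\le1-\nu^{-1}.
\]
Suppose that $\nu\to1$ along a sequence of such cycles, where $c$ and $r$ may vary. Then $H\to\mathrm{id}$ uniformly on $(-1,1)$. As $L$ contains no other point of $O$, we eventually have $\varrho<2d$. So $1$ or $-1$ is an endpoint of $F(L)$, and along a subsequence $F$ has a critical point tending to $1$ or to $-1$.

Let $U$ be the component of $F^{-1}(\D(0,3))$ containing $0$. We claim that $F|_U$ has bounded degree. The disc contains at most $13$ points of $O$. Since $f$ is injective on $O$, so does each $f^i(U)$ with $0\le i<k$. The set $f^i(U)$ meets $\R$ in an interval. If it contains the critical point, it is symmetric about it, so $f^i(q)$ is among the $13$ points of $O$ closest to the critical point. This happens for at most $26$ values of $i$, and the claim follows.

Let $\phi\colon\D(0,1)\to U$ be the Riemann map with $\phi(0)=0$ and $\phi'(0)>0$. Then $P:=F\circ\phi/3$ is a Blaschke product of bounded degree with $P(0)=0$. Since $U\supset H(\D(0,1))$, we have $\frac15\le\phi'(0)\le3$. Along a subsequence, $\phi$ converges to a univalent map $\phi_\infty$ and $P$ converges to a finite Blaschke product $P_\infty$. Since $H\to\mathrm{id}$, we have $3P_\infty=\phi_\infty$. So $P_\infty$ is univalent, hence a rotation, and $F\to\mathrm{id}$ locally uniformly on $\D(0,3)$. This contradicts the presence of a critical point near $\pm1$.
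\end{proof}

\begin{lemma}\label{neutral}
There is an absolute constant $\kappa_1\in(0,\frac1{20})$ such that, if $k\ge1$, $x$ is $k$-free, $Df^k(x)>0$ and $|x_k-x|\le\kappa_1\rho(x)$, then $Df^k(x)\ge1+\kappa_1$.
\end{lemma}

\begin{proof}
Put $F=f^k$. Call $z$ \emph{slow} if it is $k$-free, $0<DF(z)\le3$ and $|F(z)-z|\le\rho(F(z))/10$. For such $z$ we have $e_k(z)\le4$. By \eqref{exp}, $|z_l|>3r$ for $1\le l\le k$, and consequently $|z|>2r$.

We may assume that $DF(x)\le2$, so that $x$ is slow. Put $y_0=F(x)$ and $y_1=x$. Suppose that we have found slow points $y_1,\dots,y_i$ with $F(y_j)=y_{j-1}$. For $0\le l\le k$, let $g_l$ be the branch of $f^{-(ik-l)}$ on $\D(y_0,\rho(y_0))$ with $g_l(y_0)=f^l(y_i)$. Put $y_{i+1}:=g_0(x)$. By induction, $F(y_{i+1})=g_k(x)=y_i$. The Koebe theorem and \eqref{exp} give
\[
|f^l(y_{i+1})-f^l(y_i)|\le C\kappa_1\rho(f^l(y_i)),\qquad DF(y_{i+1})=DF(x)\frac{g_0'(y_0)}{g_0'(x)}=DF(x)(1+O(\kappa_1)).
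\]
Since $|f^l(y_i)|>2r$, the point $y_{i+1}$ is slow if $\kappa_1$ is small.

The sequence $(y_i)$ is a backward orbit, so it is bounded. It is monotone, because $y_{i+1}-y_i=g_0(x)-g_0(y_0)$ and $g_0$ is increasing. Its limit is a fixed point of $F$ whose orbit avoids $(-r,r)$. Lemma~\ref{mult} gives $(1+C\kappa_1)DF(x)\ge1+\kappa_0$.
\end{proof}

\begin{proposition}\label{noise}
The number $\eta(r)$ is finite, and for every $m$-free point $x$,
\[
\sum_{k=0}^m\frac{\sigma^2}{|Df^k(x)|^2}\le C\rho(x)^2\,\frac{\eta(r)^2}{r^4}.
\]
\end{proposition}

\begin{proof}
Partition $\R$ into intervals $Y$ with $\kappa_1\rho/4\le|Y|\le\kappa_1\rho$ on $Y$. Consider the times $k\le m$ at which $x_k$ lies in a given $Y$ and $Df^k(x)$ has a given sign. Along these times $|Df^k(x)|$ grows geometrically, by Lemma~\ref{neutral}. Together with \eqref{exp} this gives $\sum_{k:\,x_k\in Y}e_k(x)^{-2}\le C$. Hence
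\[
\sum_{k=0}^m\frac1{\rho(x)^2|Df^k(x)|^2}=\sum_{k=0}^m\frac{e_k(x)^{-2}}{\rho(x_k)^2}\le C\sum_Y|Y|^{-2}\le C\int_\R\rho^{-3}<\infty .
\]
Taking $x=c$ shows that $\eta(r)<\infty$, and Lemma~\ref{labels} finishes the proof.
\end{proof}

With $x=c_k$, the proposition bounds the tail of the sum in \eqref{eta}. So there is an absolute constant $K_1\ge1$ such that
\begin{equation}\label{tail}
D_kr^2\ge K_1\rho(c_k)\quad\Longrightarrow\quad\sum_{j\le k}\sigma^2D_j^{-2}\ge\tfrac12\eta(r)^2 .
\end{equation}
For $k>p(r)$ the conclusion is trivial.

\subsection{Subsolutions away from the critical point}\label{s53}

\begin{proposition}\label{exterior}
Given $t$ and $\eps>0$ there is $K=K(t,\eps)$ with the following property. If $r$ is $K$-expanding and $\eta(r)\le r^2/K$, then every subsolution satisfies
\[
\int_{B(x,w)\setminus B_r}V\le\eps\,w^s\av{0,r}\qquad\text{whenever }w\ge\rho(x).
\]
In particular, $V=0$ if $\av{0,r}=0$.
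\end{proposition}

\begin{proof}
Let $M:=\sup_x\av{x,\rho(x)}<\infty$. If $w\ge\rho(x)$, then $\rho\le2w$ on $B(x,w)$. Covering $B(x,w)$ by intervals $B(y,\rho(y))$ with bounded overlap, we get $\av{x,w}\le CM$. So, for all $x$ and $w$,
\begin{equation}\label{cover}
\av{x,w}\le CM\max\{1,(\rho(x)/w)^s\}.
\end{equation}

Let $\Lambda>1/\kappa$, and let $K$ be large in terms of $\Lambda$. For $|z|\ge r$ put $w_k:=|Df^k(z)|\rho(z)/\Lambda$, and let $m$ be the first time at which $w_m\ge\kappa\rho(z_m)$. By \eqref{exp}, this happens no later than the first entrance of the orbit into $(-r,r)$. For $k\le m$ we have $w_k\ge\rho(z_k)/(4\Lambda)$, and Proposition~\ref{noise} gives $\sum_{k\le m}\sigma^2/w_k^2\le C\Lambda^2/K^2$. The time $m$ is finite. For a bounded orbit this follows from the last inequality, and for an unbounded orbit from $|Df^k(z)|/|z_k|\to\infty$. Now \eqref{move} and \eqref{cover} give
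\[
\av{z,\rho(z)/\Lambda}\le CM+C\Lambda^{2+s}K^{-2}M\le CM .
\]
The constant does not depend on $\Lambda$, and since $s>1$ we gain by subdividing. For $w\ge\rho(x)$, cover $B(x,w)\setminus B_r$ by intervals $B(z,\rho(z)/\Lambda)$ with bounded overlap. Their radii are at most $2w/\Lambda$, so
\[
\int_{B(x,w)\setminus B_r}V\le CM\Lambda^{-t}w^s .
\]
If $B(x,\rho(x))$ meets $B_r$, then $\rho(x)\ge r/2$, because $\rho\ge r$ on $B_r$. Thus $M\le C\Lambda^{-t}M+C\av{0,r}$. For large $\Lambda$ this gives $M\le C\av{0,r}$, and the proposition follows.
\end{proof}

\subsection{Conclusion}
Take $t=\frac12$ and let $V$ be a subsolution. By Proposition~\ref{KR} it is enough to prove that $V=0$. We shall choose a small $\eps$, then a large $L$, and then $K_0$.

Write $r_0=r_\sigma$, and let $\rho^0$ be the function $\rho$ of the scale $r_0$. We first check that
\begin{equation}\label{six}
r_0^2\le\eta(r_0)\le6r_0^2 .
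\end{equation}
By definition, $\eta(r_0)\ge r_0^2$ and $\eta(2r_0)<4r_0^2$. If $k=p(2r_0)$ is infinite, then $\eta(r_0)=\eta(2r_0)$. Otherwise \eqref{crit} gives $D_kr_0^2\ge(K_0-2)r_0/4\ge K_1\rho^0(c_k)$, and \eqref{tail} gives $\eta(r_0)\le\sqrt2\,\eta(2r_0)$.

From now on $\rho$ and $\rho_1$ refer to the scale $r:=Lr_0$. This scale is $(K_0/L)$-expanding and $\eta(r)\le6r^2/L^2$, so Proposition~\ref{exterior} applies to it. Put $w_*:=\kappa r_0^2/K_1$, and let $N$ be the first index with $D_Nw_*\ge\kappa\rho(c_N)$. By \eqref{crit},
\begin{equation}\label{lower}
D_kw_*\ge\rho_1(c_k)/(CL^2)\qquad(k\le p(r)).
\end{equation}
Hence $N\le p(r)$ if $K_0/L^3$ is large. If $p(r)=\infty$, then $D_k\to\infty$, so $N$ is finite in every case. Since $\rho\ge\rho^0$, we can apply \eqref{tail} at the scale $r_0$, and obtain
\begin{equation}\label{enough}
\sum_{k\le N}\frac{\sigma^2}{(D_kw_*)^2}\ge1 .
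\end{equation}

We claim that
\begin{equation}\label{large}
\av{c_k,u}\le C\eps\av{0,r}\qquad\text{if }k\le N\text{ and }u\ge\max\{D_kw_*,\kappa\rho(c_k)\}.
\end{equation}
The part of $B(c_k,u)$ outside $B_r$ is controlled by Proposition~\ref{exterior}. If $B(c_k,u)$ meets $B_r$, then \eqref{lower} gives $(K_0/L)r\le\rho_1(0)\le CL^2u+r$. So for large $K_0$ the contribution $(r/u)^s\av{0,r}$ of $B_r$ is at most $\eps\av{0,r}$. This proves \eqref{large}.

Let $w^*:=L_1r_0^2$, where $L_1\ge9$ is an absolute constant, and put
\[
M':=\sup\{\av{c_k,D_kw}:1\le k\le N,\ w\ge w^*\}<\infty .
\]
Given $k$ and $w$, apply \eqref{move} from $c_k$ up to the first $n\ge k$ with $D_nw\ge\kappa\rho(c_n)$. We have $n\le N$. By \eqref{large} and \eqref{six},
\[
M'\le C\eps\av{0,r}+CL_1^{-2}M' .
\]
We fix $L_1$ so that this gives $M'\le C\eps\av{0,r}$.

It remains to bound $\av{0,r}$ by $M'$. Apply \eqref{smax} to the tower $u\mapsto f^{k-1}(c+w_*u)$, $1\le k\le N$, using \eqref{enough} and the bound $\sigma\le6D_kr_0^2$ from \eqref{six}. We get $\bV\le CM'w_*^t$ on $B(c,w_*)$. For $w\ge w_*$ we have $\int_{B(c,2w)}\bV\le\int_{B(c,2w+w^*)}V\le CM'w^s$. By \eqref{sub} and a dyadic decomposition,
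\[
\int_{B_r}V\le C\int_0^{r^2}y^{-s/2}\,\bV(c+y)\,dy\le CM'\sum_{i\ge0:\ 2^iw_*\le r^2}(2^iw_*)^{s/2}\le CM'r^s .
\]
Thus $\av{0,r}\le C\eps\av{0,r}$, with $C$ independent of $\eps$, $L$ and $K_0$. For small $\eps$ we conclude that $\av{0,r}=0$, and so $V=0$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec6}

Fix $f$ as in the theorem. We argue along sequences and pass to subsequences freely. Constants may depend on the sequence, and $o(\cdot)$ refers to the limit along it.

\subsection{Scales which are not expanding}
An open symmetric interval is \emph{nice} if the orbit of its boundary never enters it. The first return map to a nice interval $T$ has at most one central branch, which is $f$ followed by a diffeomorphism onto $T$. All its other branches are diffeomorphisms onto $T$.

Suppose that $0$ is recurrent. Let $I^0\supset I^1\supset\cdots$ be the principal nest of the last renormalization of $f$. Thus $I^0$ is nice, and $I^{m+1}$ is the central domain of the first return map to $I^m$. Let $m_1<m_2<\cdots$ be the indices $m$ for which the first return of $0$ to $I^{m-1}$ lies outside $I^m$. The decay of geometry \cite{L94,GSS,S06} states that this sequence is infinite and that
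\begin{equation}\label{decay}
|I^{m_i+1}|/|I^{m_i}|\to0 .
\end{equation}

\begin{lemma}\label{dich}
Fix $K$, and let $r\to0$ be a sequence of scales which are not $K$-expanding. Along a subsequence there are integers $p$ such that
\[
f^p(B_r)\subset B_{Kr}\qquad\text{and}\qquad \frac1r\min_{1\le j<p}|c_j|\to\infty .
\]
\end{lemma}

\begin{proof}
The second condition of Definition~\ref{defexp} always holds for our map, so $f^j(B_r)\subset B_{Kr}$ for some $j\ge1$. In particular $0$ is recurrent. Let $i$ be the largest index with $|I^{m_i+1}|\ge r$. If $|I^{m_{i+1}}|/r\to\infty$, replace $i$ by $i+1$. By \eqref{decay}, along a subsequence the intervals $T:=I^{m_i}$, $T':=I^{m_i+1}$ and $T'':=I^{m_{i+1}}$ satisfy
\[
r=o(|T|),\qquad|T'|=o(|T|),\qquad|T''|\le Cr .
\]
Let $g=f^p\colon T'\to T$ be the central branch. Then $c_j\notin T$ for $1\le j<p$, which is the second claim. Also $I^{m+1}=g^{-1}(I^m)$ for $m_i\le m<m_{i+1}$. So $g$ moves each point of $T'\setminus T''$ outwards by one level of the nest, and $g(0)\in I^{m_{i+1}-1}\setminus T''$.

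Since $T$ is nice, $f^j|_{B_r}$ is a composition of branches of the return map to $T$. Suppose that one of them is not central. Let $Y$ be the domain of the first such branch, and let $Z$ be the image of $B_r$ just after it. Some composition of non-central branches, possibly empty, maps $Z$ into $T'$ or into $B_{Kr}$. So $Z$ has hyperbolic length $o(1)$ in $T$. The pull-backs of $Y$ along $g(0),g^2(0),\dots$ lie in annuli $I^m\setminus I^{m+1}$, so they avoid $0$. Hence an interval $U\supset[c,c+r^2]$, with $f^{-1}(U)\subset T''$, is mapped diffeomorphically onto $T$ by an iterate which sends $[c,c+r^2]$ to $Z$. The right endpoint of $U$ is within $Cr^2$ of $c$. So the hyperbolic length of $[c,c+r^2]$ in $U$ is bounded below, which is a contradiction.

Thus $f^j=g^a$ on $B_r$ for some $a\ge1$. Let $x\in B_r$. If $g(x)\notin T''$, then $|g(x)|\le|g^a(x)|\le Kr$, and this applies to $x=0$. If $g(x)\in T''$, then $|g(x)|\le|g(0)|\le Kr$.
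\end{proof}

\subsection{The renormalized chain}
Suppose that $\lambda(c,\sigma)\le0$ along a sequence $\sigma\to0$. For each fixed $r$ the sum in \eqref{eta} is finite. Indeed, if $p(r)=\infty$, then all sufficiently small scales are $K_0$-expanding, and Proposition~\ref{noise} applies. Hence $r_\sigma\to0$. By Theorem~\ref{thm1}, $r_\sigma$ is not $K_0$-expanding. Let $p$ be given by Lemma~\ref{dich}, and let $R:=\min_{1\le j<p}|c_j|$. Note that $p\to\infty$.

For $1\le j\le p$, let $h_j$ be the branch of $f^{-(p-j)}$ on $\D(0,R)$ with $h_j(c_p)=c_j$, and put $\ell:=h_1'(0)$. On discs of radius $o(R)$ these maps are asymptotically affine, uniformly in $j$. For $j<p$ they omit $0$, so $|h_j|\ge R/2$ on such discs. On $B_{r_\sigma}$ we have $h_1(f^p(x))=c+x^2$, and this gives $r_\sigma\le C|\ell|$. If $r_\sigma=o(|\ell|)$, then $f^p$ would contract $B_{2K_0r_\sigma}$ into itself. So $|\ell|\asymp r_\sigma$, and we may assume that
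\[
G(X):=f^p(\ell X)/\ell\longrightarrow X^2+c_*\qquad\text{locally uniformly on }\mathbb C .
\]
Since $f$ has no restrictive intervals of large period, $c_*\notin(-2,\frac14)$. If $c_*=\frac14$, then $G(X)>X$ on $[0,1]$, because all cycles are repelling.

We use the tower $\varphi_j(X):=h_j(\ell X)$, $1\le j\le p$. It is defined on discs whose radius tends to infinity, and $a_j\to1$ locally uniformly with all derivatives, uniformly in $j$. Put
\[
S^2:=\sum_{j=1}^p\sigma_j^2=(1+o(1))\,\ell^{-4}\sum_{j=1}^p\sigma^2D_j^{-2}.
\]
Since $p(2r_\sigma)\ge p$ and $\eta(2r_\sigma)<4r_\sigma^2$, the sequence $S$ is bounded. The laws of the sums $\sum_j\sigma_j\xi_j$ have uniformly Gaussian tails, and we may assume that they converge to a law $\mathcal N$.

The exponent $t$ will be chosen below, in terms of limits which do not involve $V$. For each $\sigma$ take a non-zero subsolution, and write $V_0:=V_p$. This function is even, and \eqref{sub} gives
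\begin{equation}\label{fold}
V_0\le|G'|^{-t}\,\bV_1\circ G .
\end{equation}

Let $K=K(t,\frac1{30})$ be given by Proposition~\ref{exterior}. There is $L_0$ such that, for each fixed $L\ge L_0$, the scale $L|\ell|$ is eventually $K$-expanding. Otherwise Lemma~\ref{dich} would produce the same integer $p$ and give $|G(L)|\le KL$. Also $\eta(L|\ell|)\le C\ell^2$. So, after increasing $L_0$, Proposition~\ref{exterior} eventually applies at this scale. We may therefore normalize $V$ by
\begin{equation}\label{norm}
\int_{-L_0}^{L_0}V_0=1 .
\end{equation}
With $x=0$, the proposition gives $\int_{-2L}^{2L}V_0\le2^{1/4}\int_{-L}^LV_0$. With $x=c_j$ and $w=3L^2|\varphi_j'(0)|$, it gives $\int_{-L^2}^{L^2}V_j\le CL^s\int_{-L}^LV_0$ for $1\le j<p$. Hence, for all $L\ge1$,
\begin{equation}\label{growth}
\limsup\int_{-L}^LV_0\le CL^{1/4},\qquad\limsup\max_j\int_{-L}^LV_j\le CL .
\end{equation}

We may assume that $V_0\,dX$ converges vaguely to a measure $\mathfrak m$. We claim that, for every smooth $\chi\ge0$ with compact support,
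\begin{equation}\label{limit}
\limsup\int\chi\bV_1\le\int(\mathcal N*\chi)\,d\mathfrak m .
\end{equation}
Let $\chi_j$ be the convolution of $\chi$ with the law of $\sum_{i\le j}\sigma_i\xi_i$. These functions and their derivatives have uniformly Gaussian tails. Let $\zeta$ be a smooth cut-off, equal to $1$ on $[-L,L]$ and supported in $[-L-1,L+1]$. For large $L$, Taylor's formula gives
\[
N_j(\zeta\chi_{j-1})\le\zeta\chi_j+\sigma_j^2\big(o(1)+Ce^{-L}\big)\mathbf 1_{[-2L,2L]} .
\]
Iterate with \eqref{step} and \eqref{dual}, pass to the limit using \eqref{growth}, and let $L\to\infty$. This proves \eqref{limit}.

We now reach a contradiction in each of two cases.

\subsection{The renormalized noise does not vanish}
Suppose that $S$ is bounded below. Then $\mathcal N$ is non-degenerate, symmetric and log-concave, with Gaussian tails. So it has a density bounded by $Ce^{-|X|}$.

By \eqref{smax}, applied to translates of the tower, the functions $\bV_1$ are locally uniformly bounded. By \eqref{fold}, $\mathfrak m$ has a density $V_\infty$, which is not zero by \eqref{norm}. From \eqref{fold} and \eqref{limit} we get
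\[
V_\infty(X)\le|2X|^{-t}g(X),\qquad g(X):=(\mathcal N*V_\infty)(X^2+c_*).
\]
With \eqref{growth}, this gives $\mathfrak m\{L\le|X|\le2L\}\le CL^{1/2-s}\to0$. So the continuous function $g$ tends to zero at infinity. Let $(Y_i)$ be the Markov chain which applies $X\mapsto X^2+c_*$ and then adds noise with law $\mathcal N$. Then
\begin{equation}\label{g}
g(X)\le\E_X\big[|2Y_1|^{-t}g(Y_1)\big].
\end{equation}

This chain escapes to infinity uniformly. If $L$ is large and $|Y_0|\ge L$, then with probability at least $\frac12$ we have $|Y_i|\ge L+i$ for all $i$. From every starting point the chain leaves $[-L,L]$ with positive probability. For $c_*\ge\frac14$, use positive values of the noise. For $c_*\le-2$, use values near a negative constant, and the fact that escaping points are dense for parameters below $-2$. By compactness, the time and the probability can be chosen uniformly. It follows that
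\[
\psi(X):=1+\E_X\sum_{i\ge0}e^{-|Y_i|}
\]
is bounded. It is lower semicontinuous, and $\E_X\psi(Y_1)=\psi(X)-e^{-|X|}$. Moreover $\E_X(|2Y_1|^{-t}-1)^+\le Cte^{-|X|}$. If $t$ is small in terms of $c_*$ and $\mathcal N$, we obtain
\[
\E_X\big[|2Y_1|^{-t}\psi(Y_1)\big]<\psi(X)\qquad\text{for all }X .
\]
The function $g/\psi$ attains its maximum, and \eqref{g} forces this maximum to be zero. So $V_\infty=0$, which is a contradiction.

\subsection{The almost parabolic case}
Suppose that $S\to0$, so that $\mathcal N$ is the Dirac mass at $0$. Put $X_a:=G^a(0)$ and $\theta:=S^{4/5}$.

\smallskip\noindent\emph{Step 1: the return map is almost parabolic.}
The scale $r':=|c_p|/(2K_0)$ is comparable to $|\ell|$ and smaller than $r_\sigma$, so $\eta(r')\ge r_\sigma^2\asymp\ell^2$. It is eventually $K_0$-expanding, since otherwise Lemma~\ref{dich} would produce the same $p$ and give $|c_p|\le|c_p|/2$. We apply \eqref{tail} at this scale with $k=(a+1)p$, using $f^{ip+j-1}\circ\varphi_1=\varphi_j\circ G^i$. As long as $X_1,\dots,X_{a+1}$ stay bounded, we find that
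\begin{equation}\label{par}
|DG^a(X_1)|\ge C(1+|X_{a+1}|)\quad\Longrightarrow\quad S^2\sum_{i=0}^a|DG^i(X_1)|^{-2}\ge1/C .
\end{equation}
If $c_*\ne\frac14$, the critical orbit of $X^2+c_*$ escapes to infinity or lands on the repelling fixed point $2$, and it never returns to $0$. The hypothesis of \eqref{par} then holds for a fixed $a$, which contradicts $S\to0$.

So $c_*=\frac14$. On $[0,1]$, the function $d(X):=G(X)-X$ has a minimum $\gamma>0$ at a point $X_*\to\frac12$, and $\gamma\to0$. With $x:=X-X_*$ and a number $b\to1$,
\begin{equation}\label{taylor}
d=\gamma+bx^2+O(|x|^3)\asymp\gamma+x^2,\qquad G'=1+2bx+O(x^2).
\end{equation}
Since $d\circ G=(G'+O(d))\,d$ and $\sum_ad(X_a)$ telescopes, we have $DG^{a-1}(X_1)\asymp d(X_a)$ while $X_a\le1$. The hypothesis of \eqref{par} holds a bounded number of steps after $X_a$ passes $\frac34$. Hence $1\le CS^2\int_0^1d^{-3}\le CS^2\gamma^{-5/2}$, that is, $\gamma\le C\theta$.

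\smallskip\noindent\emph{Step 2: there is no mass beyond $\frac12$.}
Let $X_0>\frac12$ and $\chi(X):=X^{-s}\mathbf 1_{X>X_0}$. By \eqref{growth}, $\int\chi\,d\mathfrak m<\infty$. Approximating $\chi$ from below and using \eqref{fold} and \eqref{limit}, we get
\[
\int\chi\,d\mathfrak m\le\Big(\frac{X_0^2+1/4}{2X_0^2}\Big)^s\int\chi\,d\mathfrak m .
\]
The factor is smaller than $1$, so $\mathfrak m$ vanishes on $(\frac12,\infty)$. With \eqref{limit}, this gives
\begin{equation}\label{exit}
\int_{3/4}^{L_0}V_0\to0,\qquad\int_{3/4}^1\bV_1\to0 .
\end{equation}

\smallskip\noindent\emph{Step 3: a barrier.}
Put $\delta:=\sqrt\gamma+S^{2/3}\le C\sqrt\theta$ and $y:=x/\delta$. We may assume that $S^2/(6\delta^3)\to\alpha$ and $\gamma/\delta^2\to\beta$, and then $\alpha+\beta>0$. Let $Z(y):=y^2+\beta$ and $J(y):=\pi+\arctan y$. The equation $Z\Psi-\alpha\Psi'=J$ has the positive solution $\Psi=J/Z$ if $\alpha=0$, and
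\[
\Psi(y)=\frac1\alpha\int_y^\infty J(z)\exp\Big(-\frac1\alpha\int_y^zZ\Big)\,dz\qquad\text{if }\alpha>0 .
\]
Integration by parts shows that $\Psi=J/Z+O(|y|^{-5})$ as $|y|\to\infty$, and this expansion may be differentiated. The function $Q_0:=\Psi'/\Psi$ satisfies $\alpha(Q_0'+Q_0^2)-ZQ_0-2y=-J'/\Psi$, and the right side is bounded above by a negative constant. Put $Q:=Q_0-2ty/(1+y^2)$. Replacing $Q_0$ by $Q$ and $2y$ by $2sy$ changes the left side by $O(t)$, uniformly in $y$. We fix $t$, in terms of $\alpha$ and $\beta$, so that
\begin{equation}\label{ricc}
\alpha(Q'+Q^2)-ZQ-2sy\le-\kappa_2<0\qquad\text{on }\R .
\end{equation}
With a large constant $A$, define two functions on $[0,1]$ by
\[
\frac{\psi'}{\psi}=\frac{Q(y)}\delta+A+\frac{S^2}{(x^2+\theta)^3},\quad\psi(1)=1,\qquad\text{and}\qquad\Omega:=(x^2+\theta)^{-2-s}.
\]
Since $Q=-2s/y+O(y^{-2})$ and $S^2=\theta^{5/2}$, we have $\psi\asymp(x^2+\delta^2)^{-s}$. Both $\phi=\psi$ and $\phi=\Omega$ satisfy $|\phi^{(i)}|\le C_i(|x|+\delta)^{-i}\phi$.

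Let $\kappa_3$ be a small constant, to be fixed in Step 4. Let $0\le\zeta\le1$ be a smooth function supported in $(0,\frac45]$, non-decreasing on $(0,\frac34]$ and equal to $1$ on $[\kappa_3,\frac34]$. For $\phi\in\{\psi,\Omega\}$ and $1\le j\le p$ we claim that
\begin{equation}\label{round}
\int\zeta\phi\,\bV_j\le\int\zeta\Big(\phi+\tfrac16(\sigma_j^2+\dots+\sigma_p^2)\phi''+o(\delta)\phi\Big)V_0+O(S^2).
\end{equation}
Put $\Theta_i:=\sigma_j^2+\dots+\sigma_i^2$ and $\phi_i:=\phi+\Theta_i(\frac16\phi''+\eps\delta^{-2}\phi)$, with $\eps>0$ fixed. These functions are eventually positive. We have $S/\delta\to0$ and $\mathcal D_i^2\phi=\phi''+o(\delta^{-2})\phi$. So Taylor's formula eventually gives $N_i(\zeta\phi_{i-1})\le\zeta\phi_i+C\sigma_i^2\mathbf 1_{[0,1]}$. The last term comes from the region where $\zeta$ is not constant, on which $\phi$ and its derivatives are bounded. Iterating, and using \eqref{growth} and $S^2\le\delta^3$, we obtain \eqref{round}.

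Let $\widehat\psi$ be the bracket in \eqref{round} for $\phi=\psi$ and $j=1$. Since $S^2/(\delta\sqrt\theta)=o(\delta)$,
\[
\log(\widehat\psi/\psi)=\delta\alpha(Q'+Q^2)+o(\delta).
\]
On the support of $\zeta$, \eqref{taylor} and the boundedness of $y^2Q+2sy$ give
\[
\int_X^{G(X)}\frac Q\delta+s\log G'(X)=\delta(ZQ+2sy)+o(\delta)+O(x^2),
\]
where the last term does not depend on $A$. The other two terms of $\psi'/\psi$ contribute at least $Ad+S^2d/(C(x^2+\theta)^3)$ to $\log(\psi\circ G/\psi)$. Choose $A$ so that $Ad$ absorbs $O(x^2)$. Then \eqref{ricc} gives
\begin{equation}\label{barrier}
e^{\Delta}\,\widehat\psi\,(G')^{-s}\le\psi\circ G,\qquad\Delta:=\frac1C\Big(\delta+x^2+\frac{S^2x^2}{(x^2+\theta)^3}\Big).
\end{equation}
We have $\zeta(X)\le\zeta(G(X))$ unless $G(X)>\frac34$. Therefore \eqref{fold}, \eqref{barrier}, \eqref{exit} and \eqref{round} yield
\[
\int\zeta e^\Delta\widehat\psi\,V_0\le\int\zeta\psi\,\bV_1+o(1)\le\int\zeta\widehat\psi\,V_0+o(1).
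\]
So $\int\zeta\psi\Delta V_0\to0$. Considering $|x|\ge\delta$ and $|x|\le\delta$ separately, and using $\delta\le C\sqrt\theta$, we see that $1+S^2\Omega\le C\psi\Delta$. Hence
\begin{equation}\label{vanish}
\int\zeta\,(1+S^2\Omega)\,V_0\to0 .
\end{equation}

\smallskip\noindent\emph{Step 4: the critical point.}
Let $a_0$ be the last index with $X_{a_0}\le X_*-\sqrt\theta$ before the orbit passes $X_*$. Since $\sum_{a\le a_0}d(X_a)\le1$, for small $\kappa_3$ the maps $G^{a-1}$, $a\le a_0$, are univalent with bounded distortion on $\D(X_1,1000\kappa_3)$. So the maps
\[
u\longmapsto\varphi_j\big(G^{a-1}(X_1+\kappa_3u)\big),\qquad1\le a\le a_0,\quad1\le j\le p,
\]
form a tower. Its noise steps are comparable to $\sigma_j/d(X_a)\le CS^{1/5}$. The sum of their squares is comparable to $S^2\theta^{-5/2}=1$, because $\gamma\le C\theta$. For small $\kappa_3$ the intervals $G^{a-1}(B(X_1,8\kappa_3))$ are disjoint, and on them $\zeta=1$ and $x^2+\theta\asymp d(X_a)$. By \eqref{smean}, \eqref{round} and \eqref{vanish},
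\[
\sup_{B(X_1,\kappa_3)}\bV_1\le C\sum_{j=1}^p\sigma_j^2\int\zeta\,\Omega\,V_j\le CS^2\int\zeta\,\Omega\,V_0+o(1)\to0 .
\]
By \eqref{fold}, $\int_0^{\kappa_3}V_0\to0$. Together with \eqref{vanish} and \eqref{exit}, this gives $\int_0^{L_0}V_0\to0$. Since $V_0$ is even, this contradicts \eqref{norm}. \qed

\section{Proof of Theorem \ref{thm3}}

Define $h_j$, $\ell$ and $\varphi_j$ as in Section~\ref{sec6}, and put $g=f^p$. If $K$ is large, the maps $h_j$ are nearly affine on $\D(0,2K_0R/\sqrt K)$, and $|h_j|\ge R/2$ there for $j<p$. On $J=B_b$ we have $h_1(g(x))=c+x^2$. The inclusion $g(J)\subset J$ gives $b\le C|\ell|$, and the bound on the multiplier at the boundary gives $|\ell|\le Cb$. So, on the scale $b$, the map $g$ is $C^2$-close to a quadratic polynomial. We assume that the fixed endpoint is $b$; the other case is its mirror image. Then $g(x)>x$ on $(b,2b]$.

\subsection{Proof of item 1}
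For $b<r\le R$ we have $p(r)=p$. Hence $r:=r_\sigma=\sqrt{\sigma\Gamma_2}$, and $\sqrt K\,b\le r\le R/\sqrt K$. By Theorem~\ref{thm1} it is enough to show that $r$ is $K_0$-expanding.

For large $K$,
\[
h_1([b,2K_0r])\subset[c+b^2,\,c+b^2+CK_0rb]\subset f([b,r]).
\]
So $g^a(B_r)\supset[b,2K_0r]$ for all $a\ge1$. For $0<j<p$ and $a\ge0$, the interval $f^{ap+j}(B_r)$ contains $h_j(b)$, which has modulus at least $R/2$. This proves the first condition of Definition~\ref{defexp}.

Suppose that the second condition fails, so that all iterates are monotone on $[0,r]$. The intervals $g^a([b,2b])$ increase to a bounded interval $[b,b')$, and every point of $(b,b')$ converges to $b'$ under $g$. The cycle of $b'$ is non-repelling, so it attracts the critical orbit. Hence $b'\in f^j(J)\subset h_j(J)$ for some $0<j<p$. The interval $(b,b')$ then contains a point $h_j(x)$ with $b<|x|\le2b$. Applying $f^{p-j}$, we find that $g^a(x)\to f^{p-j}(b')\in J$. But $g^a(x)=g^a(|x|)\to b'\notin J$, which is a contradiction.

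\subsection{Proof of item 2}
If $c_p=0$, the map $G(X)=g(\ell X)/\ell$ is $C^1$-close to $X^2$ on $[-1,1]$. Moreover $\sum_j\sigma_j\le C\sigma\Gamma_1/b^2\le C/K$. In the coordinate $X$, any $p$ consecutive random steps starting in $[-\frac14,\frac14]$ act as $\Phi_{p,\xi_p}\circ\dots\circ\Phi_{1,\xi_1}\circ G$. For large $K$ this map sends $[-\frac14,\frac14]$ into itself, with derivative at most $\frac34$ in modulus. The union of all random images of $B_{|\ell|/4}$ is a compact invariant set, so by Proposition~\ref{unique} it carries $\mu$. Therefore $\lambda(c,\sigma)\le p^{-1}\log\frac34<0$.

Finally, the points of $h_1((-R,R))\supset B(c,Rb/C)$ have bounded orbits. So $Rb\le C(q-|c|)$, where $q$ is the positive fixed point of $f$. Since $p\ge2$ forces $c\le-\frac34$, we have $q-|c|\le C(\sqrt{2|c|}-|c|)$. As $\Gamma_2\ge1$, the amplitude $Kb^2/\Gamma_2$ satisfies Hypothesis~\ref{H1} when $R/b$ is large. \qed

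\end{document}
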